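\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill\rule{4pt}{8pt}\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\ot}{\otimes}
\newcommand{\cO}{{\cal O}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cD}{{\cal D}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{te}{Theorem}[section]
\newtheorem{lm}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{re}[te]{Remark}

\begin{document}
\title{Cocycle Twists of Compact and Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every unitary 2-cocycle on the dual of a compact group is
induced from a closed subgroup whose identity component is abelian. In
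particular, a compact group with nonabelian identity component, such as
$SU(n)$, has no ergodic action of full multiplicity on a factor. This
settles a problem going back to the work of Landstad and Wassermann. We
also prove the algebraic counterpart: a reductive group in
characteristic zero has a minimal Hopf 2-cocycle only if its identity
component is a torus. Both results rest on the fact that over $\Fb$
every Hopf 2-cocycle on an affine algebraic group comes from a finite
subgroup scheme, which we prove by lifting power relations. The Appendix
contains the result on finite group schemes of central type that is
needed to return to characteristic zero.
\end{abstract}

\section{Introduction and preliminaries}

Let $G$ be an affine group scheme over an algebraically closed field
$k$, with coordinate Hopf algebra $\cO(G)$. A Hopf 2-cocycle deforms the
multiplication of $\cO(G)$ without changing its monoidal category of
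comodules, and a basic problem is to find all such cocycles. If $G$ is a
compact group and $\cO(G)$ is its algebra of representative functions,
the unitary cocycles have a second meaning. An action of $G$ on a von
Neumann algebra is called ergodic of full multiplicity if each
irreducible representation occurs with multiplicity equal to its
dimension. M. Landstad \cite{la} and A. Wassermann \cite{w2} showed that
these actions are classified by unitary cocycles.

Two cases have long been understood. For compact abelian groups one gets
the usual 2-cocycles of the character group \cite{opt}. For finite groups
one gets subgroups with a nondegenerate 2-cocycle \cite{mo}. Cocycles can
be induced from closed subgroups, and the problem is whether a compact
group has any unitary cocycles besides those induced from subgroups with
abelian identity component. It includes the question whether a connected
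nonabelian group can act with full multiplicity on a factor, which is the
full multiplicity case of V. Jones' problem on ergodic actions on the
hyperfinite II$_1$ factor. Wassermann answered this question for $SU(2)$
and for a few other groups of small rank \cite{w3,w4}. For the
$q$-deformations of compact semisimple groups with $q\neq1$, S. Neshveyev
and M. Yamashita \cite{ny} proved that all unitary cocycles come from the
maximal torus, but their method gives no information at $q=1$.

On the algebraic side, P. Etingof and S. Gelaki reduced the problem to
minimal cocycles, and it has been solved for unipotent groups \cite{eg}
and connected nilpotent groups \cite{g1}. Recent papers of Gelaki treat
connected solvable groups \cite{g3} and reductive groups whose identity
component is a torus \cite{g4}. To our knowledge it has remained open
whether any other reductive group has a minimal cocycle.

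The purpose of this paper is to settle both questions. We prove that no
other reductive group has a minimal cocycle (Theorem \ref{reductive}),
and that every unitary cocycle for a compact group is induced from a
subgroup with abelian identity component (Theorem \ref{compact}). As a
by-product, all cocycle twists of affine algebraic groups in
characteristic zero are noetherian (Theorem \ref{noeth}).

Our use of powers is suggested by the lifting of Nichols algebras \cite{as}, as
carried out by M. Beattie, S. D\u{a}sc\u{a}lescu and \c{S}. Raianu in
\cite{bdr}. There a quantum binomial formula collapses at a root of
unity, so that certain powers have a very simple comultiplication. Each
such power is set equal to an element of lower degree with the same
comultiplication. The differences generate a Hopf ideal, and their
leading terms force the quotient to be finite dimensional. In Section 2
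we apply a similar construction to a twist of $\cO(GL_n)$ in characteristic
$p$. The $p^s$-th powers of the generators span a matrix coalgebra for
each $s$, and we equate one of these coalgebras with an earlier one. Over
$\Fb$, a counting argument shows that the cotriangular structure factors
through one of the resulting quotients. In Section 3 we reduce cocycles
modulo large primes and obtain the main theorems. The group theory needed
for this is in the Appendix.

\medskip
We recall the basic notions from \cite{eg,bi}. A {\em cocycle} on
$\cO(G)$ is a convolution invertible bilinear form $\sigma$ such that
$\sigma(a,1)=\sigma(1,a)=\epsilon(a)$ and
$$\sum\sigma(a_1,b_1)\sigma(a_2b_2,h)=\sum\sigma(b_1,h_1)\sigma(a,b_2h_2).$$
The twist $H=\cO(G)^\sigma$ is the Hopf algebra with the same coalgebra
structure and with product
$a\cdot b=\sum\sigma(a_1,b_1)a_2b_2\sigma^{-1}(a_3,b_3)$. This formula
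and its inverse show that
\begin{equation}\label{subco}
C\cdot C'=CC'\quad\mbox{for all subcoalgebras }C,C'.
\end{equation}
Write $\Rep G$ and $\cM^H$ for the categories of finite dimensional right
comodules over $\cO(G)$ and $H$. The identity functor, with the maps
$$\xi_{X,Y}(x\ot y)=\sum x_0\ot y_0\,\sigma^{-1}(x_1,y_1),$$
is a monoidal equivalence $\Rep G\to\cM^H$. Composing with the forgetful
functor gives a {\em fiber functor} $F_\sigma$, that is, an exact faithful
linear monoidal functor to vector spaces. We do not require fiber
functors to be symmetric. Every fiber functor which preserves dimensions
is isomorphic to some $F_\sigma$, and two cocycles are {\em gauge
equivalent} if their fiber functors are isomorphic. A cocycle is {\em
induced} from a closed subgroup scheme $K$ if it is pulled back along
$\cO(G)\to\cO(K)$.

The symmetry of $\Rep G$ becomes the symmetry
$$c_{X,Y}(x\ot y)=\sum y_0\ot x_0\,r(x_1,y_1),\qquad
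r(a,b)=\sum\sigma(b_1,a_1)\sigma^{-1}(a_2,b_2),$$
of $\cM^H$. The cotriangular form $r$ satisfies
\begin{equation}\label{rform}
r(a\cdot b,h)=\sum r(a,h_1)r(b,h_2),\qquad
r(h,a\cdot b)=\sum r(h_1,b)r(h_2,a),
\end{equation}
and $r(b,a)=r(Sa,b)$, where $S$ is the antipode of $H$. Its left and right
radicals coincide and form a Hopf ideal $I$. The cocycle is {\em minimal}
if $I=0$. By (\ref{rform}), each $X\in\cM^H$ is a left $H$-module via
$$a\rightharpoonup x=\sum x_0\,r(a,x_1).$$
This is the only $H$-module structure that we put on a comodule.

If $G=GL_n$, we write $V$ for the natural comodule, with basis
$v_1,\ldots,v_n$ and coaction $v_j\mapsto\sum_iv_i\ot t_{ij}$, and we put
$c=c_{V,V}$. We denote by $A_m$ the subcoalgebra of homogeneous
polynomials of degree $m$ in the $t_{ij}$, and by $A$ the sum of the
$A_m$.

\begin{lm}\label{basic}
(i) The $H$-submodules of $X\in\cM^H$ are its $H/I$-subcomodules, and the
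$H$-linear maps between them are the $H/I$-colinear maps.

(ii) If $G=GL_n$, then $A$ is the subalgebra of $H$ generated by the
$t_{ij}$, and $H$ is generated by $A$ and the inverse of $\det\in A$. The
image of $H$ in $\End(V^{\ot m})$ is generated by the operators
$t_{ij}\rightharpoonup$, whose matrix entries are universal integer
polynomials in the entries of $c$.
\end{lm}

\pf (i) The functionals $r(a,-)$ separate the points of $H/I$, so they
give all the functionals on any finite dimensional subspace.

(ii) The first statement follows from (\ref{subco}). On a finite
dimensional module, the inverse of $\det$ acts as a polynomial in $\det$.
Finally $c_{V,X}(v_j\ot x)=\sum_i(t_{ij}\rightharpoonup x)\ot v_i$, and
$c_{V,V^{\ot m}}$ is a product of $m$ copies of $c$. \qed

Let $K$ be a finite group scheme and $\psi\in\cO(K\times K)^\times$ a
normalized 2-cocycle with values in $\mathbb G_m$. The twisted group
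algebra $k_\psi K$ is the space $\cO(K)^*$ with product
$(x*y)(f)=(x\ot y)(\psi\,\Delta f)$. We say that $K$ is of {\em central
type} if $k_\psi K$ is a full matrix algebra for some $\psi$. We shall
use the following known results.

\begin{te}\label{known}
(i) (Gelaki \cite{g2}.) Let $K$ be a finite group scheme. Every cocycle
on $\cO(K)$ is gauge equivalent to one induced from a closed subgroup
scheme of central type.

(ii) (Jordan.) There is a number $j(n)$ such that every finite subgroup
of $GL_n(\mathbb C)$ has an abelian normal subgroup of index at most
$j(n)$.

(iii) (Fong--Swan, see \cite[Theorem 38]{se}.) If $k$ has characteristic
$p$, every simple module over a finite $p$-solvable group is the
reduction of a representation in characteristic zero. Hence the
conclusion of (ii) also holds for finite $p$-solvable subgroups of
$GL_n(k)$ which act semisimply on $k^n$.
\end{te}

Throughout, $G^0$ is the identity component of $G$, and reductive groups
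need not be connected.

\section{Liftings of power relations in positive characteristic}

In this section $k=\Fb$. Fix a cocycle $\sigma$ on $\cO(GL_n)$ and keep
the notation of Section 1. The entries of $c$ lie in a finite subfield
$\mathbb F$ of $k$.

For $s\geq0$ and $q=p^s$, the symmetric group $S_q$ acts on the
$H$-comodule $V^{\ot q}$ by means of $c$. Let $V_s$ be the image of the
invariants of this action in the coinvariants. It is a subquotient
comodule of $V^{\ot q}$, and as a subquotient vector space it is defined
over $\mathbb F$. Choose a basis of $V_s$ defined over $\mathbb F$, and
let $u^{(s)}_{ij}\in H$ be the corresponding matrix coefficients. Thus
\begin{equation}\label{deltau}
\Delta(u^{(s)}_{ij})=\sum_lu^{(s)}_{il}\ot u^{(s)}_{lj},\qquad
\epsilon(u^{(s)}_{ij})=\delta_{ij}.
\end{equation}

\begin{lm}\label{powers} The following hold for all $s\geq0$.
\begin{enumerate}
\item $V_s$ has dimension $n$. The span $C_s$ of the $u^{(s)}_{ij}$
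equals the span of the powers $t_{ij}^q$, computed in the commutative
algebra $\cO(GL_n)$.
\item All the scalars $r(u^{(s)}_{ij},t_{i'j'})$ lie in $\mathbb F$.
\end{enumerate}
\end{lm}

\pf 1. The equivalence $\Rep GL_n\to\cM^H$ is symmetric and is the
identity on comodules. So the isomorphism class of $V_s$ may be computed
in $\Rep GL_n$. There the invariants are spanned by the orbit sums of the
tensors $v_{i_1}\ot\cdots\ot v_{i_q}$. The orbit sum of content
$(a_1,\ldots,a_n)$ maps to
$$\frac{q!}{a_1!\cdots a_n!}\;v_1^{a_1}\cdots v_n^{a_n}\in S^qV.$$
The coefficient is zero in $k$ unless some $a_i$ equals $q$. So the image
has basis $v_1^q,\ldots,v_n^q$, with matrix coefficients $t_{ij}^q$.

2. The map $c_{V^{\ot q},V}$ is a product of copies of $c$, so it is
defined over $\mathbb F$. By naturality it induces $c_{V_s,V}$, which is
therefore defined over $\mathbb F$. The scalars in question are the
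entries of $c_{V_s,V}$. \qed

By (\ref{deltau}) the matrices $u^{(s)}$ all have the same
comultiplication, although their degrees differ. So we can set a higher
power equal to a lower one, as is done in \cite{bdr} with powers of root
vectors. For $s<s'$, let $J_{s,s'}$ be the ideal of $H$ generated by the
elements
$$y_{ij}=u^{(s')}_{ij}-u^{(s)}_{ij},\qquad 1\leq i,j\leq n.$$

\begin{lm}\label{lifting}
$J_{s,s'}$ is a biideal of finite codimension in $H$.
\end{lm}

\pf We have $\epsilon(y_{ij})=0$ and
$$\Delta(y_{ij})=\sum_l\bigl(y_{il}\ot u^{(s')}_{lj}
+u^{(s)}_{il}\ot y_{lj}\bigr),$$
so $J=J_{s,s'}$ is a biideal. Put $q=p^s$ and $q'=p^{s'}$, and let
$m>n^2(q'-1)$. Every commutative monomial of degree $m$ is divisible by
some $t_{ij}^{q'}$. By Lemma \ref{powers} (1) and (\ref{subco}),
$$A_m=A_{m-q'}\cdot C_{s'}\subseteq J+A_{m-q'}\cdot C_s
\subseteq J+A_{m-q'+q}.$$
Since $q<q'$, induction on $m$ shows that the image of $A$ in $H/J$ is
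finite dimensional. This subalgebra contains the image of $\det$, hence
also its inverse. By Lemma \ref{basic} (ii) it is all of $H/J$. \qed

\begin{pr}\label{finite}
The radical $I$ contains $J_{s,s'}$ for some $s<s'$. In particular $H/I$
is finite dimensional.
\end{pr}

\pf By (\ref{rform}) and (\ref{deltau}), the maps
$$\theta_s:H\to M_n(k),\qquad
\theta_s(b)=\bigl(r(u^{(s)}_{ij},b)\bigr)_{i,j},$$
are antihomomorphisms of algebras. By Lemma \ref{powers} (2), they send
the $n^2$ generators of $A$ into the finite set $M_n(\mathbb F)$. Hence
there are $s<s'$ such that $\theta_s$ and $\theta_{s'}$ agree on these
generators. They then agree on $A$ and on the inverse of $\det$, so they
are equal. This says that $r(y_{ij},H)=0$ for all $i,j$. \qed

\begin{te}\label{charp}
Let $G$ be an affine group scheme of finite type over $k=\Fb$, let
$\sigma$ be a cocycle on $\cO(G)$, and let $H=\cO(G)^\sigma$. Then
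$\sigma$ is gauge equivalent to a cocycle induced from a finite closed
subgroup scheme $K$ of central type. Moreover, there is a monoidal
equivalence $\cM^{H/I}\simeq\Rep K$ which preserves dimensions and
identifies the functor $\Rep G\to\cM^H\to\cM^{H/I}$ with restriction.
\end{te}

\pf Embed $G$ in some $GL_n$ and pull $\sigma$ back. This does not change
$H/I$, so $H/I$ is finite dimensional by Proposition \ref{finite}. Let
$\cD=\cM^{H/I}$, and let $\Phi:\Rep G\to\cD$ be the symmetric tensor
functor in the statement. Since $H\to H/I$ is onto, every object of $\cD$
is a subquotient of some $\Phi(X)$.

We identify $\cD$ by an argument of Bezrukavnikov \cite{be}. The image
$R=\Phi(\cO(G))$ of the regular representation is a nonzero commutative
algebra in the ind-completion of $\cD$, and each $R\ot\Phi(X)$ is a free
$R$-module of finite rank. Let $R'$ be the quotient of $R$ by a maximal
ideal in this category. It is a simple $R'$-module, so subquotients of
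free $R'$-modules of finite rank are free. Thus $R'\ot Y$ is free of
finite rank for every $Y\in\cD$, and $Y\mapsto\Hom({\bf 1},R'\ot Y)$ is a
symmetric fiber functor over the field $\Hom({\bf 1},R')$. As $\cD$ has a
tensor generator and $k$ is algebraically closed, $\cD$ also has a
symmetric fiber functor over $k$ \cite[6.20]{de}. Its composite with
$\Phi$ is isomorphic to the forgetful functor, because $G$-torsors over
$k$ are trivial. By Tannaka duality, $\cD\simeq\Rep K$ for a closed
subgroup scheme $K$ of $G$, and $\Phi$ becomes restriction. The group
scheme $K$ is finite because $H/I$ is finite dimensional.

The equivalence preserves dimensions, since on both sides the dimension
is the Frobenius--Perron dimension. So the forgetful functor of $\cD$ is
$F_\tau$ for a cocycle $\tau$ on $\cO(K)$, and $\sigma$ is gauge
equivalent to the cocycle induced from $\tau$. Also
$\cO(K)^\tau\cong H/I$ as cotriangular Hopf algebras, so $\tau$ is
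minimal. If a cocycle is induced from a subgroup scheme, the ideal of
that subgroup scheme lies in the radical of $r$. Hence $\tau$ is not
gauge equivalent to a cocycle induced from a proper subgroup scheme, and
$K$ is of central type by Theorem \ref{known} (i). \qed

\begin{re}{\rm
The theorem fails over every algebraically closed field which is not
algebraic over a finite field. Such a field contains a nonzero element
$\lambda$ of infinite order, and $\sigma(x^ay^b,x^{a'}y^{b'})=
\lambda^{ab'}$ is a minimal cocycle on the two dimensional torus.}
\end{re}

\section{Twists of reductive and compact groups}

From now on $k$ has characteristic zero. A cocycle takes infinitely many
values, so it is not clear that it can be reduced modulo a prime. We
reduce only the matrix $c$, and then rebuild a cocycle from it. The use of
Steinberg modules for this purpose follows \cite{ceh}.

\begin{lm}\label{reduce}
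Let $\sigma$ be a cocycle on $\cO(GL_n)$ over $k$. There is a finitely
generated subring $\Lambda$ of $k$, containing the entries of $c$, with
the following property. For every ring homomorphism $\pi:\Lambda\to\Fb$
there is a cocycle $\bar\sigma$ on $\cO(GL_n)$ over $\Fb$ whose matrix
$\bar c$, in a suitable basis of the natural comodule, is $\pi(c)$.
\end{lm}

\pf Let ${\cal B}$ be the oriented Brauer category over $\mathbb Z$ with
loop value $n$. This is the free $\mathbb Z$-linear symmetric monoidal
category on a dualizable object of dimension $n$. The object $V\in\cM^H$
and its dual define a monoidal functor from ${\cal B}$ to vector spaces.
Every diagram is built from the finitely many crossings, cups and caps.
Let $\Lambda$ be generated by $1/n!$ and the matrix entries of the images
of these. Applying $\pi$, we get a monoidal functor $F$ from
${\cal B}\ot\Fb$ to vector spaces over $\Fb$. It sends the crossing of two
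positive strands to $\pi(c)$, and it kills the antisymmetrizer
$\sum{\rm sgn}(w)w$ on $n+1$ positive strands. Note that $p>n$.

Let $E$ be the natural representation of $GL_n$ over $\Fb$. By the
fundamental theorems of invariant theory \cite{dp}, the map
$\Fb S_m\to\End_{GL_n}(E^{\ot m})$ is onto, and its kernel is the ideal
generated by the antisymmetrizer on $n+1$ letters (zero if $m\leq n$). By
duality, the quotient of ${\cal B}\ot\Fb$ by the tensor ideal generated
by this antisymmetrizer is the full subcategory of $\Rep GL_n$ on the
tensor products of copies of $E$ and $E^*$. Since $p>n$, the exterior
powers of $E$ and $E^*$ are summands of such products. So the closure of
this subcategory under sums and summands is the category ${\cal T}$ of
tilting modules \cite[II.E]{ja}. Thus $F$ extends to a monoidal functor
on ${\cal T}$.

Tilting modules generate the bounded derived category and have no higher
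extensions between them. Hence $K^b({\cal T})\to D^b(\Rep GL_n)$ is a
monoidal equivalence, and $F$ extends to a triangulated monoidal functor
from $D^b(\Rep GL_n)$ to the derived category of vector spaces. For
$i\leq n$, the idempotent which cuts out the $i$-th exterior power has
entries in $\Lambda$, so its rank is still ${n\choose i}$ after applying
$\pi$. The exterior powers of $E$ and the inverse of the determinant
generate the Grothendieck ring. Therefore $F(X)$ has Euler characteristic
$\dim X$ for every representation $X$.

Let $St_s$ be the Steinberg module of highest weight $(p^s-1)\rho$, where
$\rho=(n-1,\ldots,1,0)$. It is tilting, so $F(St_s)$ is a nonzero vector
space in degree 0. Given $X$, choose $s$ so large that $(p^s-1)\rho+\nu$
is dominant for all weights $\nu$ of $X$ and $X^*$. By the tensor identity
and Kempf's vanishing theorem, both $X\ot St_s$ and its dual have good
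filtrations. So $X\ot St_s$ is tilting, and $F(X)\ot F(St_s)$ has
cohomology only in degree 0. The same is then true of $F(X)$. Thus $F$
restricts to an exact monoidal functor on $\Rep GL_n$ which preserves
dimensions. It is faithful, and so it is isomorphic to some
$F_{\bar\sigma}$. \qed

The point of the next result is that the bound does not depend on $m$.

\begin{pr}\label{bound}
Let $H=\cO(GL_n)^\sigma$, and suppose that $V$ is a semisimple
$H$-module. Let $U\subseteq V$ be an $H$-submodule of dimension $d$. Then
for every $m$, all composition factors of the $H$-module $U^{\ot m}$ have
dimension at most $j(d)$.
\end{pr}

\pf By Lemma \ref{basic} (i), $U^{\ot m}$ is a submodule of $V^{\ot m}$.
Fix $m$ and a composition factor $X$. Choose the basis of $V$ to be
adapted to a decomposition into simple submodules, with $U$ the sum of
some of them. Choose also a basis of $U^{\ot m}$ adapted to a composition
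series. By Burnside's theorem and Lemma \ref{basic} (ii), the matrix units
of $X$, and those of each simple summand of $V$, are noncommutative
polynomials in the operators $t_{ij}\rightharpoonup$ on that module.

Enlarge the ring $\Lambda$ of Lemma \ref{reduce} by adjoining the
coefficients of these finitely many polynomials and the entries of the
change of basis in $U^{\ot m}$ and of its inverse. Invert also all primes
up to the number $p_0(n)$ of Theorem \ref{central} in the Appendix. The
ring is still finitely generated, so it has a homomorphism $\pi$ to some
$\Fb$, and $p>p_0(n)$.

Let $\bar\sigma$ be given by Lemma \ref{reduce}, with twisted Hopf algebra
$\bar H$, radical $\bar I$ and natural comodule $\bar V$. By Lemma
\ref{basic} (ii), the action of the generators of $\bar H$ on the tensor
powers of $\bar V$ is obtained by applying $\pi$. By the choice of
$\Lambda$, the module $\bar V$ is semisimple, it has a submodule $\bar U$
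of dimension $d$, and $\bar U^{\ot m}$ has a composition factor of
dimension $\dim X$.

Now use Lemma \ref{basic} (i) and the equivalence
$\cM^{\bar H/\bar I}\simeq\Rep K$ of Theorem \ref{charp}. We obtain a
finite subgroup scheme $K\subseteq GL_n$ of central type whose natural
representation is semisimple. We also obtain a $d$-dimensional
representation $U'$ of $K$ such that $U'^{\ot m}$ has a composition factor
of dimension $\dim X$. By Theorem \ref{central}, $K$ is a finite group of
order prime to $p$. By Theorem \ref{known} (iii), its image in $GL(U')$
has an abelian subgroup of index at most $j(d)$. The simple modules of
this image therefore have dimension at most $j(d)$, and so
$\dim X\leq j(d)$. \qed

\begin{te}\label{reductive}
Let $G$ be a reductive algebraic group over an algebraically closed field
of characteristic zero. If $\cO(G)$ has a minimal cocycle, then $G^0$ is a
torus.
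\end{te}

\pf Let $V$ be a faithful representation, of dimension $n$, and pull the
cocycle back to $GL(V)$. By minimality and Lemma \ref{basic} (i),
submodules over the twisted Hopf algebra are the same as subobjects in
$\Rep G$. So $V$ is a semisimple module, and by Proposition \ref{bound}
the irreducible constituents of all the representations $V^{\ot m}$ have
dimension at most $j(n)$.

Suppose that $G^0$ is not a torus. Then $V$ has a highest weight $\lambda$
for $G^0$ with $\langle\lambda,\alpha^\vee\rangle>0$ for some simple root
$\alpha$. The representation $V^{\ot m}$ contains the irreducible
$G^0$-module of highest weight $m\lambda$, whose dimension exceeds $m$.
For $m\geq j(n)$ this is a contradiction. \qed

Now let $k=\mathbb C$, let $G$ be a compact group, and let $\cO(G)$ be the
Hopf algebra of representative functions. A cocycle is {\em unitary} if
$\xi_{X,Y}$ is unitary for all unitary representations $X,Y$. These are
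the unitary 2-cocycles on the dual of $G$. Two of them are {\em
cohomologous} if their fiber functors are unitarily isomorphic, and every
unitary fiber functor which preserves dimensions comes from a unitary
cocycle (see \cite[Section 3.1]{nt}).

\begin{te}\label{compact}
Let $G$ be a compact group. Every unitary cocycle on $\cO(G)$ is
cohomologous to one induced from a unitary cocycle on a closed subgroup
$L$ such that $L^0$ is abelian.
\end{te}

\pf Let $\sigma$ be the cocycle and $H=\cO(G)^\sigma$. Let $V$ be a
unitary representation, with matrix coefficients $t_{ij}$ in an
orthonormal basis. Let $H_V$ be the subalgebra of $H$ generated by the
$t_{ij}$ and the $S(t_{ij})$. By (\ref{subco}) it is the image of
$\cO(GL(V))^\sigma$. For every unitary representation $X$ the map
$c_{V,X}$ is unitary, so its adjoint is $c_{X,V}$. Since
$r(b,a)=r(Sa,b)$, this says that the adjoint of $t_{ij}\rightharpoonup$ on
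$X$ is $S(t_{ji})\rightharpoonup$. Thus each $H_V$, and hence also $H$,
acts on $X$ through a $*$-algebra of operators.

Let $\cD$ be the category of $H$-submodules of finite dimensional unitary
representations of $G$, with the induced inner products and the
$H$-linear maps. By the previous paragraph and Lemma \ref{basic} (i), it
is a rigid $C^*$-tensor category with simple unit and unitary symmetry
$c$. Every object is killed by some exterior power, so there are no odd
objects. By the Doplicher--Roberts theorem \cite{dr}, $\cD$ is unitarily
equivalent, as a symmetric tensor category, to $\Rep L$ for a compact
group $L$. The unitary symmetric fiber functor of $\Rep G$ is unique up
to unitary isomorphism. So the functor $\Rep G\to\cD$ is restriction
along a continuous homomorphism $L\to G$. This homomorphism is injective,
since every object of $\cD$ is a subobject of a representation of $G$.

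The forgetful functor of $\cD$ is now a unitary fiber functor $F$ on
$\Rep L$, and $F_\sigma$ is unitarily isomorphic to its composite with
restriction. A unitary tensor functor cannot increase dimensions, because
the dimension is the minimum of $\|R\|\,\|\bar R\|$ over the solutions of
the conjugate equations. Since $F$ preserves the dimensions of
restricted representations, it preserves those of their summands. Hence
$F$ comes from a unitary cocycle on $\cO(L)$, and $\sigma$ is
cohomologous to the induced cocycle.

It remains to show that $L^0$ is abelian. Let $U$ be a unitary
representation of $G$, of dimension $d$. An irreducible $L$-constituent
of $U^{\ot m}$ corresponds to a simple $H$-submodule $X$ of the same
dimension. The algebra $H$ is the directed union of the $H_V$, so there
is a unitary representation $V\supseteq U$ such that $X$ is simple over
$H_V$. The $H_V$-module $V$ is semisimple, because $H_V$ acts through a
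$*$-algebra. Proposition \ref{bound} gives $\dim X\leq j(d)$. As this
holds for all $m$, the highest weight argument in the proof of Theorem
\ref{reductive} shows that the image of $L$ in $GL(U)$ has abelian
identity component. So the image of $L^0$ is abelian. The representations
$U$ separate the points of $G$, and the result follows. \qed

\begin{co}\label{factor}
Let $G$ be a second countable compact group. Every ergodic action of $G$
of full multiplicity is induced from such an action of a closed subgroup
with abelian identity component. If the action is on a factor, then $G^0$
is abelian. In particular, a nontrivial connected compact Lie group has
an ergodic action of full multiplicity on a factor if and only if it is a
torus of dimension at least 2.
\end{co}

\pf By \cite{la,w2}, the algebra acted upon is the completion of $\cO(G)$
with the product $\sum a_1b_1\sigma^{-1}(a_2,b_2)$ and the left
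translation action, for a unitary cocycle $\sigma$. Cohomologous cocycles
give isomorphic actions. So we may assume that $\sigma$ is induced from a
cocycle $\tau$ on a subgroup $L$ as in Theorem \ref{compact}. Then
$a\mapsto\sum a_1\ot a_2|_L$ identifies this algebra with the one induced
from the $L$-algebra defined by $\tau$. The functions on $G/L$ are
central, so for a factor we must have $L=G$. For a torus, the action is on
a factor exactly when the corresponding skew bicharacter of the character
lattice is nondegenerate \cite{opt}. A nonzero lattice has such a
bicharacter if and only if its rank is at least 2. \qed

We end with an application which needs no semisimplicity. For a
commutative algebra $C$ with a rational $G$-action, let $C_\sigma$ be the
space $C$ with the product $\sum x_0y_0\,\sigma^{-1}(x_1,y_1)$. For
$C=\cO(G)$ with $G$ connected nilpotent, the next result is in \cite{g1};
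see \cite{g3} for recent work on solvable groups. The idea of proving
that a graded algebra is noetherian by passing to finite fields goes back
to \cite{atv}.

\begin{te}\label{noeth}
Let $G$ be an affine algebraic group over an algebraically closed field
$k$ of characteristic zero, and let $\sigma$ be a cocycle on $\cO(G)$. If
$C$ is a finitely generated commutative $G$-algebra, then $C_\sigma$ is
left and right noetherian. In particular $\cO(G)^\sigma$ is noetherian.
\end{te}

\pf The algebra $C_\sigma$ is a quotient of ${\rm Sym}(V)_\sigma$ for a
finite dimensional representation $V$. So we may assume that $G=GL_n$ and
$C={\rm Sym}(V)$. Then $C_\sigma=T(V)/({\rm im}(1-c))$.

Take $\Lambda$, $\pi$ and $\bar\sigma$ as in Lemma \ref{reduce}, and put
$\bar C={\rm Sym}(\bar V)$. By Theorem \ref{charp}, up to a graded
isomorphism $\bar C_{\bar\sigma}$ is the twist of $\bar C$ by a cocycle
induced from a finite group scheme $K$. In this twist, the invariants
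$\bar C^K$ are central and act by ordinary multiplication. They form a
noetherian ring over which $\bar C$ is a finite module, so
$\bar C_{\bar\sigma}$ is noetherian.

Extend $\pi$ to a valuation ring $R$ of $k$ with residue field $\Fb$, and
let $Q=T_R(R^n)/({\rm im}(1-c))$. The two fibers $C_\sigma$ and
$\bar C_{\bar\sigma}$ of $Q$ have the same Hilbert series, so the graded
components of $Q$ are free. Let $P$ be a graded left or right ideal of
$C_\sigma$. Finitely generated torsion-free $R$-modules are free, so
$P\cap Q$ is a direct summand of $Q$ in each degree. Its image in
$\bar C_{\bar\sigma}$ is therefore a one-sided ideal with the same
Hilbert series as $P$. This operation preserves strict inclusions. Thus
$C_\sigma$ has the ascending chain condition on graded one-sided ideals,
and so it is noetherian. For the last statement, take $C=\cO(G)$ with the
action of $G^{op}\times G$ and the cocycle $\sigma^{-1}\ot\sigma$. \qed

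Our results do not classify the minimal cocycles of nonreductive groups,
and they do not cover ergodic actions which are not of full multiplicity.

\medskip\noindent
{\bf Question:} Can Theorem \ref{charp} be used to describe the minimal
cocycles of an arbitrary complex affine algebraic group in terms of its
Lie algebra and its discrete subgroups?

\appendix
\section{Finite group schemes of central type}

Here $k$ is an algebraically closed field of characteristic $p>0$. The
subgroup scheme $\mu_p\times\mathbb Z/p$ of $GL_2$, formed by scalar and
unipotent matrices, is of central type for every $p$. We show that for
large $p$ nothing of this kind can act semisimply.

\begin{te}\label{central}
For every $n$ there is a number $p_0(n)$ with the following property. Let
$p>p_0(n)$, let $\dim V=n$, and let $K\subseteq GL(V)$ be a finite
subgroup scheme of central type such that $V$ is a semisimple $K$-module.
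Then $K$ is reduced, and its order is prime to $p$.
\end{te}

To define $p_0(n)$, consider the following statement.

\begin{quote}
$(*)$ If a Lie subalgebra $\fk$ of $\mathfrak{gl}_n(k)$ acts semisimply
on $k^n$, then $\fs=[\fk,\fk]$ is perfect, has nondegenerate Killing
form, and satisfies $H^2(\fs,k)=0$.
\end{quote}

\noindent
It holds in characteristic zero, where $\fk$ is reductive. For fixed $n$
it is a first order sentence in the language of rings, so it holds in all
algebraically closed fields of sufficiently large characteristic. We
choose $p_0(n)\geq\max(2,n,j(n))$ such that $(*)$ holds for $p>p_0(n)$.

Fix $K$ as in the theorem, with Lie algebra $\fk\subseteq\End(V)$, and fix
$\psi$ such that $B=k_\psi K$ is a matrix algebra. For a point $g$ of $K$
with values in a commutative algebra $R$, evaluation at $g$ is a unit
$e_g\in B\ot R$, and $e_g*e_h=\psi(g,h)e_{gh}$. So $K$ acts on the algebra
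$B$ by conjugation. Taking for $g$ the universal point, we see that an
invariant element of $B$ is central, and hence is a scalar.

\begin{lm}\label{diag}
The group scheme $K^0$ is diagonalizable.
\end{lm}

\pf We first show that $\fk$ acts semisimply on $V$. Let $E$ be the unital
subalgebra of $\End(V)$ generated by $\fk$, and let
$N=\{x\in E:{\rm tr}(xE)=0\}$. Both are $K$-submodules of $\End(V)$. Since
$p>n$, Newton's identities show that the ideal $N$ consists of nilpotent
elements. So $N$ is the Jacobson radical of $E$. If $V'$ is a simple
$K$-submodule of $V$, then $NV'$ is a proper $K$-submodule of $V'$, and
so it is zero. Thus $N=0$, and $(*)$ applies to $\fs=[\fk,\fk]$.

Let $\fm$ be the augmentation ideal of $\cO(K)$, and let
$B_1=k1\oplus\fk$ be the annihilator of $\fm^2$ in $B$. Since
$\psi\in1+\fm\ot\fm$, for $x,y\in\fk$ we have
\begin{equation}\label{star}
x*y=xy+(x\ot y)(\psi)\,1,
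\end{equation}
where $xy$ is the untwisted product in $\cO(K)^*$. Hence $B_1$ is a Lie
subalgebra of $B$ and a central extension of $\fk$ by $k$. We also have
$e_g*e_h*e_g^{-1}=\gamma(g,h)e_{ghg^{-1}}$ for an invertible function
$\gamma$ with $\gamma(g,1)=1$. So $B_1$ is $K$-stable, and $K$ acts on
$B_1/k1=\fk$ by the adjoint action.

Let $\fs'$ be the derived algebra of the preimage of $\fs$ in $B_1$. It is
$K$-stable, and by $(*)$ it maps isomorphically onto $\fs$. Suppose that
$\fs\neq0$. Let $x_1,\ldots,x_l$ be an orthonormal basis of $\fs$ for the
Killing form, and let $x_i'\in\fs'$ be the lift of $x_i$. The Killing form
is $K$-invariant, so the Casimir element $z=\sum x_i'*x_i'$ is invariant,
and therefore it is a scalar. On the other hand, (\ref{star}) gives
$z\equiv\sum x_i^2$ modulo $B_1$. Choosing $f\in\fm$ with
$x_i(f)=\delta_{i1}$, we find
$$z(f^2)=2\sum_ix_i(f)^2=2\neq0,$$
whereas scalars vanish on $\fm^2$. This contradiction shows that $\fs=0$.

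So $\fk$ is abelian and acts semisimply. It therefore contains no nonzero
nilpotent matrix, and $K$ has no subgroup scheme isomorphic to
$\alpha_p$. An infinitesimal group scheme with this property is
diagonalizable \cite[IV, \S3, 3.7]{dg}. \qed

\noindent{\bf Proof of Theorem \ref{central}.} Write
$K=K^0\rtimes\Gamma$ with $\Gamma=K(k)$. By Lemma \ref{diag}, $K^0$ is
diagonalizable, and its character group $X$ is a finite abelian
$p$-group. The cocycle $\psi$ defines a central extension $\widehat K^0$
of $K^0$ by $\mathbb G_m$. Being a connected extension of diagonalizable
group schemes, $\widehat K^0$ is diagonalizable. Let $Y$ be the set of its
characters which restrict to the identity on $\mathbb G_m$. Then $X$ acts
simply transitively on $Y$, and $\Gamma$ acts compatibly on $X$ and $Y$ by
conjugation.

The modules over $B^0=k_\psi K^0$ are the representations of
$\widehat K^0$ on which $\mathbb G_m$ acts with weight one. So $B^0$ is
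the algebra of functions on $Y$. Moreover
$B=\bigoplus_{g\in\Gamma}B^0*e_g$. The characteristic function of a
$\Gamma$-orbit in $Y$ is a central idempotent of $B$, so $\Gamma$ is
transitive on $Y$. Fix $y\in Y$, with stabilizer $\Gamma_y$ and
corresponding idempotent $\varepsilon\in B^0$. Then
$B'=\varepsilon B\varepsilon\cong k_\psi\Gamma_y$ is a matrix algebra.

We claim that $p$ does not divide $|\Gamma_y|$. Otherwise $\Gamma_y$ has a
subgroup of order $p$, and this spans a subalgebra
$D\cong k[\mathbb Z/p]$ of $B'$. The algebra $B'$ is free over $D$ and
contains $D$ as a bimodule direct summand. So every $D$-module $M$ is a
summand of $B'\ot_DM$, which is projective over $B'$ and hence over $D$.
This would make $D$ semisimple, which is false.

Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $X$. The weights
of $K^0$ on $V$ generate $X$ and are permuted by $\Gamma$. So
$[\Gamma:\Gamma']$ divides $n!$ and is prime to $p$. The group $\Gamma'$
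acts on $Y$ by translations. This gives a homomorphism $\Gamma'\to X$
whose kernel lies in $\Gamma_y$, and so $\Gamma'$ is $p$-solvable.

The socle of a simple $K$-module over the normal subgroup scheme
$K^0\times\Gamma'$ is stable under $K^0$ and $\Gamma$, so it is the whole
module. Hence $V$ is semisimple over $K^0\times\Gamma'$. Since $K^0$ acts
by a character on each simple summand, $V$ is semisimple over $\Gamma'$.
By Theorem \ref{known} (iii), $\Gamma'$ has an abelian normal subgroup of
index at most $j(n)<p$. It follows that the Sylow $p$-subgroup of
$\Gamma'$ is normal. It then acts trivially on the faithful semisimple
module $V$, so it is trivial.

Thus $p$ does not divide $|\Gamma|$. By transitivity, $|X|=|Y|$ divides
$|\Gamma|$. Since $X$ is a $p$-group, it is trivial, and so $K=\Gamma$.
\qed

\end{document}
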